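# A uniform bounded image theorem for skinning maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Minsky's uniform bounded diameter conjecture: the image of the skinning map of an acylindrical hyperbolic 3-manifold has diameter bounded in terms of the topology of the boundary alone. The bound depends only on the largest area of a boundary component. Cusps and orbifold singularities are allowed.

## 1. Introduction

Let $M$ be an orientable finite-volume hyperbolic 3-manifold with nonempty totally geodesic boundary. By Thurston's hyperbolization theorem, these are the acylindrical pared manifolds. The quasiconformal deformations $M_X$ of $M$ are parametrized by their conformal boundaries $X\in\mathcal T(\partial M)$. The cover of $M_X$ corresponding to a component $S$ of $\partial M$ is quasi-Fuchsian. One of its conformal boundary components is $X_S$, and the other defines the *skinning map*
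$$\sigma_M:\mathcal T(\partial M)\to\mathcal T(\overline{\partial M}).$$
On a disconnected surface we use the maximum of the Teichmüller metrics of the components.

Thurston's Bounded Image Theorem says that the image of $\sigma_M$ is bounded (see [Ke] for a proof). Minsky asked whether its diameter is bounded in terms of the topology of $\partial M$ alone. The question is recorded in [Ke], and is stated as a conjecture in [BKM] and [LZ, Conjecture 1.1].

### Previous results

- McMullen [Mc1] proved that $\sigma_M$ is a uniform contraction. The constant depends only on $\partial M$ (see [BKM]).
- Kent [Ke] bounded the diameter in terms of the volume of $M$, and showed that no bound is independent of the genus.
- The diameter is small when the geodesic boundary has a very short pants decomposition (Bromberg–Kent, in [Ke]), or is thick and has a very deep collar (Kent–Minsky [KM]).
- Bromberg, Kent and Minsky [BKM] bounded the image of an $\varepsilon$-thick Teichmüller ray starting at the geodesic structure, in terms of $\varepsilon$ and $\partial M$.
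- Luo and Zhang [LZ] proved the conjecture for reflection groups, for deformations that preserve the reflection symmetry.

### New results

**Theorem A.** *For every $k$ there is $D_k$ such that, if every component of $\partial M$ has $|\chi|\le k$, then*
$$\operatorname{diam}\sigma_M(\mathcal T(\partial M))\le D_k .$$

This proves the conjecture, with a constant that is also independent of the number of boundary components. It follows from a more general statement, in which torsion is allowed.

**Theorem B.** *For every $A$ there is $D(A)$ with the following property. Let $\Gamma_0$ be a Kleinian group whose limit set has area zero and whose domain of discontinuity consists of at least three disjoint round discs. Suppose that the quotient of each disc by its stabilizer has hyperbolic area at most $A$. Let $f$ be any quasiconformal map of the sphere such that $f\Gamma_0f^{-1}$ is a group of Möbius maps.*

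*Let $U_0$ be one of the discs, $G_0$ its stabilizer, and $\Omega_0=\hat{\mathbb C}\setminus\overline{U_0}$. Then the Teichmüller distance between $\Omega_0/G_0$ and $f(\Omega_0)/fG_0f^{-1}$, marked by $f$, is at most $D(A)$.*

For Theorem A, let $\Gamma_0$ uniformize $M$. It is geometrically finite, so its limit set has area zero [Ah]. The surfaces $f(\Omega_0)/fG_0f^{-1}$ are the components of $\sigma_M(X)$, so $D_k=2D(2\pi k)$ works. Theorem B also extends the diameter bound of Luo and Zhang to deformations without symmetry. We do not compute $D(A)$.

As an application, Minsky's bounded geometry criterion [Mi] holds for glued manifolds, with constants that do not depend on the pieces.

**Corollary C.** *Let $N$ be a closed hyperbolic 3-manifold obtained by gluing compact acylindrical manifolds $M_1,M_2$ along a connected boundary $S$ of genus $g$. Let $X^i$ be the structure on $S$ that is totally geodesic in $M_i$. Then the cover of $N$ corresponding to $S$ is $L(g)$-bilipschitz, preserving markings, to the quasi-Fuchsian manifold with conformal boundary $X^1,X^2$.*

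*Suppose also that neither $X^i$ has a curve shorter than the Margulis constant. Then an upper bound on the subsurface coefficients $d_Y(X^1,X^2)$ gives a positive lower bound on the lengths in $N$ of all essential curves of $S$, and conversely. These estimates depend only on $g$.*

### Method

Our first step resembles the device by which Minsky [Mi, §§2.5, 3, 4] obtains constants depending only on the surface. Every place in the convex core of a surface group is near a pleated surface of bounded area. That surface supplies a short group element, and discreteness then restricts what else can pass through the same place. We apply these facts to all conjugates of the boundary groups at once.

The short elements are used to estimate a discrete modulus that does not change under deformation. It is a version of Schramm's transboundary modulus [S] and the carpet modulus of Bonk and Merenkov [BM]. Luo and Zhang used a different invariant modulus, defined on a Coxeter graph, for the same purpose.

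In §5 we give weight zero to many components and show that curves pay for them elsewhere. This idea is due to Esmayli and Rajala [ER], and was developed by Li and Rajala [LR]. Their estimates require components uniformly far from straight segments, and we have no such control. Instead, §4 uses the short elements to make families of nearly straight curves cross each other.

## 2. Short elements and packing

Fix $\Gamma_0$ and $f$ as in Theorem B. Put $\Gamma=f\Gamma_0f^{-1}$, and let $\Lambda_0,\Lambda$ be the two limit sets. A *spot* is a component of $\hat{\mathbb C}\setminus\Lambda$. Spots are open quasidiscs. Each point lies in the closure of at most two spots, since this holds for disjoint round discs. Write $\Gamma_U$ for the stabilizer of a spot $U$, and $d(U)\in(0,\infty]$ for its Euclidean diameter.

Constants depend only on $A$ and the parameters indicated. In particular they never depend on the dilatation of $f$. We may postcompose $f$ with any Möbius map, so every estimate holds in every Möbius coordinate.

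Call a Möbius map *long* if its order is infinite or greater than $6$. By the classification of elementary discrete groups, two long elements of such a group have the same fixed points.

**Lemma 1.** *For each compact $\mathcal K\subset\mathrm{PSL}_2(\mathbb C)$ there are a neighbourhood $W$ of the identity and a constant $C$, depending only on $\mathcal K$, such that:*

(a) *every nontrivial $g\in\Gamma\cap W$ is long and has the same fixed points as every long $h\in\Gamma\cap\mathcal K$;*

(b) *at most $C$ spots are stabilized by a long element of $\Gamma\cap\mathcal K$.*

*Proof.* Choose $W$ so small that its nontrivial elements are long and
$$|\operatorname{tr}^2g-4|+|\operatorname{tr}[g,h]-2|<1\qquad(g\in W,\ h\in\mathcal K).$$
Jørgensen's inequality [J] makes the discrete group $\langle g,h\rangle$ in (a) elementary. This proves (a).

By Brouwer's theorem, each element of $\Gamma_U$ has a fixed point in $\overline U$. If $\Gamma\cap W$ contains some $g\ne1$, every spot in (b) therefore has a fixed point of $g$ in its closure. There are at most four such spots. Otherwise $\Gamma\cap\mathcal K$ has boundedly many elements, and each nontrivial one stabilizes at most four spots. ∎

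**Lemma 2.**

(a) *There is a compact set $\mathcal K_0$ such that, if $0\in U$ and $d(U)=1$, then $\Gamma_U\cap\mathcal K_0$ contains a long element.*

(b) *For each $c>0$, at most $C(c)$ spots have spherical diameter at least $c$.*

*Proof for torsion-free $\Gamma$.* This case suffices for Theorem A. Torsion is treated in §7.

The group $\Gamma_U$ is quasi-Fuchsian with limit set $\partial U$, and has one of finitely many topological types. The injectivity radius in the convex core of a quasi-Fuchsian manifold is bounded above in terms of the topological type. This is the consequence of Thurston's interpolation of pleated surfaces recorded in [KT]; see [F, §5] for a statement allowing cusps, and [Bo] for a generalization.

If $\partial U$ has spherical diameter at least $c/3$, its convex hull passes within a bounded distance of the origin of $\mathbb H^3$. Hence $\Gamma_U$ contains an element of infinite order in a compact set $\mathcal K(c)$. This proves (a), and Lemma 1(b) bounds the number of such spots.

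We may assume $c\le1$. Any other spot of diameter at least $c$ contains the complement of a disc of radius $c/3$, so there is at most one. ∎

Rescaling (b) gives the *packing bound*:

**(P)** For each $\lambda\ge1$, at most $C(\lambda)$ spots with $d(U)\ge t/\lambda$ meet a given Euclidean disc of radius $t$.

## 3. A modulus carried by the spots

Call a curve $\gamma$ *regular* if it is rectifiable and both $\gamma\cap\Lambda$ and $f^{-1}(\gamma)\cap\Lambda_0$ have one-dimensional Hausdorff measure zero. Subcurves and $\Gamma$-translates of regular curves are regular. A regular curve spends zero arclength in $\Lambda$.

A *weight* is a nonnegative function $w$ on the set of spots. Put
$$\|w\|^2=\sum_U w(U)^2,\qquad \ell_w(\gamma)=\sum_{U\cap\gamma\ne\emptyset}w(U).$$
Each spot is counted once, however often $\gamma$ visits it. A weight is *admissible* for a family $\mathcal G$ of curves if $\ell_w(\gamma)\ge1$ for every regular $\gamma\in\mathcal G$. Let $\operatorname{mod}\mathcal G$ be the infimum of $\|w\|^2$ over admissible weights.

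This modulus is $\Gamma$-invariant and subadditive. If every curve of $\mathcal G$ has a subcurve in $\mathcal G'$, then $\operatorname{mod}\mathcal G\le\operatorname{mod}\mathcal G'$.

**Lemma 3.** *There is an absolute constant $C_0$ with the following property. Let $\mathcal G,\mathcal G'$ be families of curves whose spherical diameters have a positive lower bound. If every curve of $\mathcal G$ meets every curve of $\mathcal G'$, then*
$$\min(\operatorname{mod}\mathcal G,\operatorname{mod}\mathcal G')\le C_0 .$$

*Proof.* Apply $f^{-1}$, so that the spots become round discs, and use the spherical metric. Let $\delta>0$ be the infimum of the diameters of the curves in the two families. By symmetry, assume that some $\gamma_*\in\mathcal G'$ has diameter at most $2\delta$. Choose $x\in\gamma_*$ and set
$$w(V)=\frac2\delta\operatorname{diam}\big(V\cap B(x,3\delta)\big).$$

Let $\gamma\in\mathcal G$ be regular and choose $y\in\gamma\cap\gamma_*$. The 1-Lipschitz function $\operatorname{dist}(y,\cdot)$ takes every value of $[0,\delta/2]$ on $\gamma\cap B(x,3\delta)$. Its values on $\gamma\cap\Lambda_0$ form a null set. Thus $\ell_w(\gamma)\ge1$.

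Suppose a disc $V$ of radius $\rho$ meets $B(x,3\delta)$. Then $V\cap B(x,4\delta)$ contains a disc of radius $\min(\rho,\delta/2)$. Hence
$$w(V)^2\le C\delta^{-2}\operatorname{area}(V\cap B(x,4\delta)).$$
Summing over the disjoint discs $V$ proves the lemma. ∎

## 4. Nearly straight curves

For a segment $E$, let $\mathcal S(E,\varepsilon)$ be the family of curves that stay within $\varepsilon$ of $E$ and have one endpoint within $\varepsilon$ of each end of $E$. For a disc $Q$ of radius $r$, let $\mathcal S_\tau(Q)$ be the union of the families $\mathcal S(E,\tau r)$ over all diameters $E$ of $Q$.

**Lemma 4.** *There are constants $n\ge2$, $\tau\in(0,1)$ and $C_1$ such that every bounded spot $U$ has an associated disc $Q_U=B(p_U,r_U)$ with*
$$r_U=n\,d(U),\qquad U\subset B(p_U,2r_U),\qquad \operatorname{mod}\mathcal S_\tau(Q_U)<C_1 .$$

*Proof.* Normalize so that $0\in U$ and $d(U)=1$. Lemma 2(a) gives $h\in\Gamma_U\cap\mathcal K_0$ with $h^2\ne1$.

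After enlarging $\mathcal K_0$, we may assume that $h^2$ lies outside a fixed neighbourhood of the identity. Indeed, choose $\varepsilon_0$ so that the exponential map is injective on the ball of radius $5\varepsilon_0$. If $h^2=\exp\xi$ with $0<|\xi|<\varepsilon_0$, replace $h$ by a power $\exp(m\xi)$ with $\varepsilon_0\le m|\xi|\le2\varepsilon_0$.

We claim that there is an integer $n\ge2$, depending only on $A$, for which one can always find $|p|\le n$ such that
$$\operatorname{mod}\mathcal S(E,1/n)\le C_0\quad\text{for every diameter $E$ of }B(p,n).\tag{1}$$
This proves the lemma with $Q_U=B(p,n)$ and $\tau=1/(2n^2)$, because $\mathcal S_\tau(Q_U)$ is covered by $O(n^2)$ of the families in (1).

Suppose the claim fails. For each $n$, choose a counterexample with group $\Gamma_n$, spot $U_n$ and element $h_n$. For each $p\in\mathbb Q+i\mathbb Q$ with $|p|\le n$, choose a diameter $E_n(p)$ of $B(p,n)$ that violates (1). Pass to a subsequence along which:

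- $h_n\to h$, where $h^2\ne1$;
- $\overline{U_n}$ converges in the Hausdorff metric to an $h$-invariant compact subset of $\mathbb C$ of diameter $1$;
- for each rational $p$, the direction of $E_n(p)$ converges, giving a line $L(p)$ through $p$.

Let $g$ be either $1$ or $h$, and let $g_n$ be correspondingly $1$ or $h_n$. We show that $g(L(p))$ cannot cross $L(p')$ transversally at a point $g(z)$ with $z$ and $g(z)$ finite.

If it did, then for large $n$ every curve of $g_n\mathcal S(E_n(p),1/n)$ would meet every curve of $\mathcal S(E_n(p'),1/n)$. This is because the two curves would contain subcurves crossing a fixed small parallelogram about $g(z)$, between its two different pairs of opposite sides. By $\Gamma_n$-invariance, both families have modulus greater than $C_0$. This contradicts Lemma 3.

Taking $g=1$ shows that all the lines $L(p)$ are parallel. Suppose that $h'(p)$ is not real at some rational point $p$ other than the pole. Then $h(L(p))$ is transverse to the common direction near $h(p)$. It therefore crosses $L(p')$ transversally for rational $p'$ close to $h(p)$, which is impossible.

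So $h'$ is real on a dense set, and $h(z)=az+b$ with $a$ real. Since $h$ preserves a compact set of diameter $1$, it is the identity or a half-turn. This contradicts $h^2\ne1$. ∎

## 5. The main estimate

**Proposition 5.** *For each $c>0$, the family of all curves of spherical diameter at least $c$ has modulus at most $C(c)$.*

*Proof.* In one of the coordinates $z/2$ and $1/(2z)$, such a curve has a subcurve in the unit disc $\mathbb D$ whose endpoints are at least $a=a(c)\in(0,1]$ apart. It suffices to bound the modulus of the family $\mathcal F$ of curves in $\mathbb D$ with endpoints at least $a$ apart.

Call a spot $V$ meeting $\mathbb D$ *small* if $n\,d(V)\le a/8$, and *big* otherwise. By (P), there are boundedly many big spots. The discs $Q_V$ of the small spots lie in $B(0,2)$. Put
$$\eta=(\tau/20)^2,\qquad \kappa=2/\eta .$$
The *hole* $\eta Q$ of a disc $Q$ of radius $r(Q)$ is the concentric open disc of radius $\eta\, r(Q)$.

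### Step 1. Selecting discs

By (P), the discs $Q_V$ of the small spots can be listed in order of nonincreasing radius. Go through the list. Select $Q$ if, for every previously selected $Q'$, either $\overline Q\cap\overline{Q'}=\emptyset$ or
$$\overline Q\subset Q'\setminus\overline{\eta Q'}\quad\text{and}\quad r(Q)\le\eta\,r(Q').\tag{2}$$
From now on, "hole" means the hole of a selected disc. The holes are pairwise disjoint, so
$$\sum_{Q\text{ selected}}r(Q)^2\le4/\eta^2.\tag{3}$$
The selection rule also gives the following.

**(H)** If $Q$ is selected, every hole that meets $\overline Q$ lies in $Q$ and has radius at most $\eta\,r(Q)$.

Call a small spot $V$ *hidden* if $B(p_V,3r_V)$ lies in a hole, and *exposed* otherwise. If $V$ is hidden, its hole contains the open $d(V)$-neighbourhood of $\overline V$ and has radius at least $d(V)$. We claim that
$$\sum_{V\text{ exposed}}d(V)^2\le C.\tag{4}$$

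Assign an exposed spot $V$ to $Q'=Q_V$ if that disc was selected. Otherwise assign it to an earlier selected disc $Q'$ that prevented the selection of $Q_V$. In either case $r_V\le r(Q')$, the closed discs meet, and one of the following holds:

- $r_V>\eta\,r(Q')$;
- $\overline{Q_V}$ meets $\partial Q'$;
- $\overline{Q_V}$ meets $\overline{\eta Q'}$. In this case $B(p_V,3r_V)$ meets $\partial(\eta Q')$, since $V$ is exposed.

In all three cases $p_V$ is within $r_V/\eta$ of $\partial Q'\cup\partial(\eta Q')$.

Let $t=2^{-j}r(Q')$ with $j\ge0$. The $t/\eta$-neighbourhood of these two circles is covered by $C2^j$ discs of radius $t$. By (P), at most $C'2^j$ spots assigned to $Q'$ have $r_V\in(t/2,t]$. Summing over $j$, the spots assigned to $Q'$ satisfy $\sum r_V^2\le2C'r(Q')^2$. Now (3) gives (4).

### Step 2. The weight

For each selected $Q$, choose $w_Q$ admissible for $\mathcal S_\tau(Q)$ with $\|w_Q\|^2\le C_1$. Let $w$ be the smallest weight such that:

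- $w(V)\ge1$ for big $V$;
- $w(V)\ge d(V)$ for exposed $V$;
- $w\ge r(Q)\,w_Q$ for every selected $Q$.

By (3) and (4), $\|w\|^2\le C(a)$. It remains to prove that
$$\ell_w(\gamma)\ge\frac a{2(1+2\kappa)}\tag{5}$$
for every regular $\gamma\in\mathcal F$. We may assume that $\ell_w(\gamma)<\infty$ and that $\gamma$ meets no big spot. Parametrize $\gamma$ by arclength on $[0,T]$, and fix $\varepsilon>0$.

### Step 3. Erasing repeated visits

Choose a finite set $\mathcal Q$ of selected discs such that $\gamma$ spends length less than $\varepsilon$ in the holes of the other selected discs. Then choose a finite set $\mathcal V$ of spots met by $\gamma$ such that $\gamma$ spends length less than $\varepsilon$ outside $\bigcup\mathcal V$, and
$$\sum_{V\notin\mathcal V,\ V\cap\gamma\ne\emptyset}w_Q(V)<\frac12\qquad(Q\in\mathcal Q).\tag{6}$$
This is possible because $\gamma$ is regular and $r(Q)\ell_{w_Q}(\gamma)\le\ell_w(\gamma)<\infty$.

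Set $t_0=0$. If $\gamma$ visits $\bigcup\mathcal V$ after time $t_{i-1}$, let $s_i$ be the infimum of the times of these visits. Choose $V_i\in\mathcal V$ whose visits accumulate at $s_i$ from the right, and put $t_i=\sup\gamma^{-1}(V_i)$. The spots $V_i$ are distinct, so the process stops. Call the disjoint intervals $J_i=(s_i,t_i)$ *jumps*. The points $\gamma(s_i),\gamma(t_i)$ lie in $\overline{V_i}$, and $\gamma$ avoids $\bigcup\mathcal V$ outside $\bigcup\overline{J_i}$.

Define two curves $\alpha,\beta$ that agree with $\gamma$ off the jumps.

- On $J_i$, the curve $\alpha$ follows a rectifiable path in $\overline{V_i}$ that meets $\partial V_i$ at most in $\{\gamma(s_i),\gamma(t_i)\}$. Such a path exists because $V_i$ is a quasidisc.
- On $J_i$, the curve $\beta$ is affine.

Then $\alpha$ is regular and meets only spots met by $\gamma$. The curve $\beta$ is Lipschitz, and $|\alpha-\beta|\le d(V_i)$ on $\overline{J_i}$.

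Call $J_i$ *free* if $V_i$ is hidden in the hole of a disc of $\mathcal Q$. By convexity, $\beta(\overline{J_i})$ then lies in that hole. Let $\mu$ be the measure on $[0,T]$ given by the arclength of $\beta$ off the free jumps, plus an atom of mass $\kappa\,w(V_i)$ at each of $s_i$ and $t_i$, for every $i$. Then
$$\mu([0,T])\le2\varepsilon+(1+2\kappa)\ell_w(\gamma).\tag{7}$$

To see this, note that the complement of the jumps contributes arclength less than $\varepsilon$. Jumps across exposed spots contribute at most $\ell_w(\gamma)$, and the atoms at most $2\kappa\ell_w(\gamma)$. Finally, suppose $V_i$ is hidden in the hole of a disc not in $\mathcal Q$. Then $\gamma|_{J_i}$ either stays in that hole or travels at least $d(V_i)$ before leaving it. So $|\gamma(s_i)-\gamma(t_i)|$ is at most the length that $\gamma|_{J_i}$ spends in the hole. These jumps contribute less than $\varepsilon$ in total.

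### Step 4. Holes give no shortcuts

**Claim.** *Let $Q\in\mathcal Q$. Let $I=(s,t)$ satisfy $\beta(I)\subset Q$ and $\beta(s),\beta(t)\in\partial Q$. Then $|\beta(s)-\beta(t)|\le\mu(I)$.*

We argue by induction on the finite set $\mathcal Q$, assuming the claim for all discs of $\mathcal Q$ properly inside $Q$. Write $r=r(Q)$, $x=\beta(s)$ and $y=\beta(t)$. Suppose that
$$\mu(I)<|x-y|\le2r.\tag{8}$$

The interval $I$ is not contained in a jump. Such a jump could not be free, by (H), so $\mu$ would dominate arclength on $I$, contrary to (8). Hence every jump $J_i$ that meets $I$ has an endpoint in $I$. The atoms and (8) give
$$\sum_{J_i\cap I\ne\emptyset}w(V_i)<\eta r.\tag{9}$$
By (6), (9) and the inequality $w\ge r\,w_Q$,
$$\ell_{w_Q}(\alpha|_{\overline I})<\tfrac12+\eta<1.$$
Since $w_Q$ is admissible, it follows that
$$\alpha|_{\overline I}\notin\mathcal S_\tau(Q).\tag{10}$$
Also, each $V_i$ in (9) has $d(V_i)\le\eta r$. This follows from (9) if $V_i$ is exposed, and from (H) if it is hidden. Thus $|\alpha-\beta|\le\eta r$ on $\overline I$.

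Consider the maximal discs $Q'\in\mathcal Q$ properly inside $Q$. On each component of $I\cap\beta^{-1}(Q')$, replace $\beta$ by the affine path with the same endpoints. Call the resulting Lipschitz curve $\zeta$. By (2), $|\zeta-\beta|\le2\eta r$.

The length of $\zeta$ outside $\eta Q$ is at most $\mu(I)$. On the replaced intervals this is the induction hypothesis. At the remaining times outside $\eta Q$, the curve $\beta$ is in no hole of a disc of $\mathcal Q$, so $\mu$ dominates arclength there.

By (8), $\zeta$ must therefore meet $\eta Q$. Any path has length outside $\eta Q$ at least the distance between its endpoints minus $2\eta r$. Splitting $\zeta$ at any of its points $z$ gives
$$|x-z|+|z-y|\le|x-y|+4\eta r .$$
So $\zeta$ lies in an ellipse with foci $x,y$ and semiminor axis at most $3\sqrt\eta\,r$. In particular it stays within $3\sqrt\eta\,r$ of the chord $[x,y]$.

Since $\zeta$ meets $\eta Q$, this chord passes within $4\sqrt\eta\,r$ of the centre of $Q$. Its ends are then within $8\sqrt\eta\,r$ of the ends of the parallel diameter $E$. Hence $\alpha|_{\overline I}$, whose endpoints are within $\eta r$ of $x$ and $y$, belongs to $\mathcal S(E,14\sqrt\eta\,r)$. As $14\sqrt\eta<\tau$, this contradicts (10). The claim is proved.

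### Step 5. Conclusion

The maximal discs $Q$ of $\mathcal Q$ are disjoint. Replace $\beta$ by a chord on each component of each $\beta^{-1}(Q)$. At most two of these components contain $0$ or $T$, and each of their chords has length at most $a/4$. The claim applies to all the other components. Outside these components, $\mu$ dominates arclength. Therefore
$$a\le|\gamma(0)-\gamma(T)|\le a/2+\mu([0,T]).$$
Apply (7) and let $\varepsilon\to0$ to obtain (5). ∎

## 6. Proof of Theorem B

Put $U=f(U_0)$ and $\Omega=f(\Omega_0)$. Conjugate $\Gamma_0$ so that $\Omega_0$ is the upper half-plane $\mathbb H$. Let $\psi:\mathbb H\to\Omega$ be conformal, and let $\varphi=\psi^{-1}\circ f$ on $\hat{\mathbb R}$. This orientation-preserving homeomorphism conjugates $G_0$ to a Fuchsian group.

It suffices to show that $\varphi^{-1}$, normalized by Möbius maps, is quasisymmetric with a constant depending only on $A$. Its Douady–Earle extension is then equivariant and has bounded dilatation [BA, DE], which bounds the Teichmüller distance.

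Call a cyclically ordered quadruple *symmetric* if it is Möbius equivalent to $(1,i,-1,-i)$. Let $(x_1,\dots,x_4)$ have symmetric image under $\varphi$. After a further conjugation,
$$(x_1,x_2,x_3,x_4)=(-e^L,-1,1,e^L),\qquad L>0 .$$
We will bound $L$ from above. The same bound for the cyclically shifted quadruple bounds $L$ away from $0$. Since $(x-t,x,x+t,\infty)$ is always symmetric, this gives the Beurling–Ahlfors condition for $\varphi^{-1}$.

**A family of large curves.** Let $\Psi:\mathbb D\to\Omega$ be the Riemann map taking $1,i,-1,-i$ to the points $f(x_j)$. Postcompose $f$ with a Möbius map so that $\infty\in U$, $\Psi(0)=0$ and $\Psi'(0)=1$. For $0<t<L$ put
$$C_t=\{z\in\overline{\mathbb H}:|z|=e^t\},\qquad\gamma_t=f(C_t).$$
For almost every $t$, the set $C_t\cap\Lambda_0$ has length zero and $f$ is absolutely continuous on $C_t$. Thus almost every $\gamma_t$ is regular.

The spherical diameters of the curves $\gamma_t$ have an absolute positive lower bound. Indeed, $\Psi^{-1}(\gamma_t)$ joins opposite quarter circles, so it has diameter at least $\sqrt2$. The curves joining it to $\overline B(0,1/10)$ in $\mathbb D$ therefore have classical conformal modulus bounded below. By Koebe's theorems, $\Psi(\overline B(0,1/10))\subset B(0,1/8)$, while the endpoints of $\gamma_t$ lie outside $B(0,1/4)$. If $\gamma_t$ had very small diameter, the image family would have very small classical modulus, a contradiction.

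Proposition 5 now gives a weight with $\|w\|\le C$ and $\ell_w(\gamma_t)\ge1$ for almost every $t$. For a spot $V\ne U$, let $V_0=f^{-1}(V)\subset\mathbb H$. Let $\lambda(V)$ be the length of the interval $\{t\in(0,L):C_t\cap V_0\ne\emptyset\}$. Integration gives
$$L\le\sum_Vw(V)\lambda(V).\tag{11}$$

**The numbers $\lambda(V)$ are uniformly bounded.** Suppose that $\lambda=\lambda(V)$ is very large. Rescale $\mathbb H$ so that the midpoint of the corresponding interval is $0$. Then
$$|x_2|,|x_3|\le e^{-\lambda/2},\qquad |x_1|,|x_4|\ge e^{\lambda/2}.\tag{12}$$
The round disc $V_0$ comes close to both $0$ and $\infty$. The only closed round disc in $\overline{\mathbb H}$ containing both points is $\overline{\mathbb H}$ itself. Hence $V_0$ contains the hyperbolic disc of radius $\rho$ about $i$, where $\rho\to\infty$ as $\lambda\to\infty$.

The set $V_0$ is a hyperbolic disc or a horodisc, and its $G_0$-translates are equal or disjoint. Its quotient by its stabilizer in $G_0$ thus has area at most $A$. For large $\rho$ this stabilizer is nontrivial. It is generated by a parabolic element $g$, or by a rotation $g$ through an angle $2\pi/m$.

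In the quotient, the concentric horocycle or circle at depth $u$ inside $V_0$ has length at most $3Ae^{-u}$. So the maps $g^s$, $0\le s\le1$, move points of the unit disc about $i$ by at most $3Ae^{1-\rho}$. They are therefore uniformly close to the identity on $\hat{\mathbb R}$, in the spherical metric.

The element $\varphi g\varphi^{-1}$ is parabolic with the same direction as $g$, or elliptic with the same angle. After postcomposing $\varphi$ with an element of $\mathrm{PSL}_2(\mathbb R)$, we may assume that $\varphi$ commutes with $g$. Using the centralizer of $g$, we may also assume that $\varphi$ fixes a point $x$ not fixed by $g$.

Then $\varphi$ preserves each of the short arcs $[g^jx,g^{j+1}x]$, so it is uniformly close to the identity. By (12), $\varphi(x_2),\varphi(x_3)$ are close to $0$ and $\varphi(x_1),\varphi(x_4)$ are close to $\infty$. Such a quadruple is not symmetric. This proves that $\lambda(V)\le\lambda_0$ for a constant $\lambda_0=\lambda_0(A)\ge1$.

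**Summation.** Give the half-annulus $\{z\in\mathbb H:1<|z|<e^L\}$ the metric $|dz|/|z|$. Its area is $\pi L$. Put $m_V=\min(\lambda(V),1)$. If $m_V>0$, the intersection of $V_0$ with the half-annulus contains a round disc on which $|z|$ ranges over some interval $(R,Re^{m_V})$. That disc has area at least $c\,m_V^2$, with $c$ absolute. Thus $\sum m_V^2\le CL$. By (11),
$$L\le\lambda_0\|w\|\Big(\sum_Vm_V^2\Big)^{1/2}\le C\sqrt L .$$
This bounds $L$ in terms of $A$. ∎

## 7. Groups with torsion

Only the proof of Lemma 2 assumed that $\Gamma$ is torsion-free. We now prove that lemma in general, using the surface at infinity in place of pleated surfaces. For a spot $U$, give $\Omega_U=\hat{\mathbb C}\setminus\overline U$ its hyperbolic metric. The orbifold $\Omega_U/\Gamma_U$ has area at most $A$.

**Visible spots.** Call $U$ *$c$-visible* if it has spherical diameter at least $c$ and misses some open spherical disc $B(z,c)$. We claim that $\Gamma_U$ then has a long element in a compact set $\mathcal K(c)$.

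Take a hyperbolic disc about $z$ in $\Omega_U$ of area $13A$. Comparing areas, at least $13$ elements of $\Gamma_U$ move $z$ by at most twice its radius. A cyclic group has at most $12$ elements of order at most $6$. So either one of these elements is long, or two of them are rotations with different centres, and their commutator has infinite order. In both cases a long element moves $z$ a bounded distance in $\Omega_U$. By Koebe's distortion theorem, Möbius maps that preserve $\Omega_U$ and move $z$ a bounded distance lie in a compact set depending only on that distance and $c$.

This proves the claim, and hence Lemma 2(a). By Lemma 1(b), there are boundedly many $c$-visible spots.

**A local count.** Fix $U$, and write $\Omega=\Omega_U$ and $G=\Gamma_U$. Until further notice, distances and areas are hyperbolic in $\Omega$. Consider only spots $V\subset\Omega$ of diameter at least $1$. For $r\ge1$, let $V^r$ be the closed $r$-neighbourhood of $V$, and let $\nu_r(z)$ be the number of $V$ with $z\in V^r$. We show that
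$$\nu_r(z)\le C(r)\qquad(z\in\Omega).\tag{13}$$

A coordinate is *adapted to $z$* if $z=0$, $\infty\in U$, and $\partial\Omega$ is at Euclidean distance $1$ from $0$. By Koebe's theorem, a spot with $r\le\operatorname{dist}(z,V)\le r+1$ is $c(r)$-visible in such a coordinate. Hence each $z$ lies in boundedly many of the sets $V^{r+1}\setminus V^r$.

Let $G_V$ be the stabilizer of $V$ in $G$. As in §6, there are two possibilities for the round disc $f^{-1}(V)$. Either it is relatively compact in $f^{-1}(\Omega)$ and $G_V$ is finite cyclic, or it is a horodisc and $G_V$ is infinite cyclic and parabolic. In the second case $f$ induces a quasiconformal map of the quotient punctured discs, so $V$ lies in a horodisc. In both cases $V^r/G_V$ has finite area.

Flow for unit time along geodesics leading away from a fixed point of $G_V$. This flow commutes with $G_V$, maps $V^r$ into $V^{r+1}$, and multiplies area by at least $e$. Therefore
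$$\operatorname{area}(V^r/G_V)\le\operatorname{area}\big((V^{r+1}\setminus V^r)/G_V\big).$$
Summing over the $G$-orbits of spots gives
$$\int_{\Omega/G}\nu_r\le C(r)\qquad(r\ge1).\tag{14}$$

Call $z$ *thin* if some nontrivial $g\in G$ moves every point of the closed unit disc about $z$ by less than $\varepsilon$. Call such a $g$ a *witness*. In an adapted coordinate, witnesses are close to the identity. By Lemma 1(a), we can choose $\varepsilon=\varepsilon(r,A)$ so that the following hold at each thin point $z$:

- all witnesses have the same fixed points;
- any $V$ with $\operatorname{dist}(z,V)=r$ has one of those fixed points in its closure.

If $z$ is not thin, boundedly many elements of $G$ move $z$ by at most $2$. So the unit disc about $z$ maps to $\Omega/G$ with bounded multiplicity. On this disc $\nu_{r+1}\ge\nu_r(z)$, and (14) gives (13).

The thin set is open, and the fixed point set of the witnesses is locally constant on it. The thin set is not all of $\Omega$, since $G$ is nonelementary. So a thin point $z$ can be joined, through thin points, to a point $z'$ that is not thin. A spot counted by $\nu_r(z)$ but not by $\nu_r(z')$ is at distance exactly $r$ from a thin point of this path. Its closure thus contains one of at most two fixed points. Hence $\nu_r(z)\le\nu_r(z')+4$, and (13) is proved.

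**Proof of Lemma 2(b).** We return to the spherical metric, and may assume that $c$ is small. It remains to bound the size of any finite collection of spots, each of which meets every open disc of radius $c$.

Move the configuration along a path of Möbius maps until, for the first time, a member $U$ misses a disc $B(z,c)$. Every member still comes within $c$ of every point, so it has diameter at least $1$. The members that miss $B(z,c/2)$ are $c/2$-visible, and their number is bounded.

By the Schwarz lemma, the others come within hyperbolic distance $2$ of $z$ in $\Omega_U$. They have hyperbolic diameter at least $1$, because the hyperbolic disc of radius $3$ about $z$ has spherical diameter $O(c)$ by Koebe's theorem. Their number is at most $\nu_2(z)$, which is bounded by (13). ∎

## 8. Proof of Corollary C

In Thurston's construction of the metric on $N$, the cover corresponding to $S$ is quasi-Fuchsian. Its two conformal boundary components are values of $\sigma_{M_1}$ and $\sigma_{M_2}$ (see [Ke, Introduction]). By Theorem B they are within distance $D(4\pi(g-1))$ of $X^1$ and $X^2$, suitably oriented.

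The two quasi-Fuchsian groups in the statement are therefore conjugate by a map of uniformly bounded dilatation. Such a conjugacy extends to an equivariant, uniformly bilipschitz map of $\mathbb H^3$ [Mc2, Theorem 2.5 and Corollary B.23]. The last assertion follows by applying the Bounded Geometry Theorem of [Mi] to the manifold with conformal boundary $X^1,X^2$. ∎
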